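\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled]{algorithm2e}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\alg}{\mathsf{Alg}}
\newcommand{\opt}{\mathsf{Opt}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\d}{\,\mathrm{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Additively Competitive Combinatorial Auctions,\\ and Ratio $5/8$ for Online Allocation in Random Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an online combinatorial auction, buyers with unknown valuations arrive in a uniformly random order, and each must be given a bundle of the remaining items on arrival. For a single item this is the secretary problem, whose additive \emph{regret} was recently studied by Mahdian, Mao, Sun, Wang and Wang.

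We determine the optimal regret of auctions with XOS buyers to within $2\%$. With $m$ items, each worth at most $1$, a regret of $3m/8=0.375\,m$ is achievable, and no algorithm can guarantee less than $m/e\approx0.368\,m$. In adversarial order the answer is exactly $m/2$. The same argument gives a \emph{competitive ratio} of $5/8$ in random order for AdWords with arbitrary bids, for edge-weighted matching with free disposal, and for online maximum coverage. The best earlier ratios we know of are $0.5096$, $0.5368$ and $0.5096$, and for maximum coverage no ratio above $1-1/e\approx0.632$ is possible. All of these guarantees come from one inequality about posterior sampling in random order. The algorithms need no prior or samples, but they are not computationally efficient.
\end{abstract}

\section{Introduction}

Online allocation asks how to commit scarce resources before the demand for them is known. There are three standard models of that demand: it may be adversarial, it may be i.i.d., or it may be an adversarial set presented in \emph{random order}. For several central problems the greedy algorithm has competitive ratio $1/2$ in the first model and $1-1/e$ in the second \cite{DJSW11,KPV13}. The random-order model lies between them and has been much harder to understand. For online submodular welfare maximization, the known guarantees are $0.5052$ \cite{KMZ15} and $0.5096$ \cite{BFFG19}.

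Mahdian, Mao, Sun, Wang and Wang \cite{MMSWW26} proposed to judge random-order algorithms by their \emph{regret}, the additive loss against the offline optimum when values lie in $[0,1]$. For the secretary problem they placed the optimal regret between $0.152$ and $0.190$, far below the value $1-1/e$ of the classical rule. They suggested revisiting other online decision models from this viewpoint.

In this work we do so for combinatorial auctions with XOS buyers, a class that contains unit-demand and submodular buyers. The optimal competitive ratio for these auctions is $1/e$ \cite{KRTV13}, which gives a regret of $1-1/e\approx0.632$ per item. We show that the optimal regret per item is close to $1/e$.

Why is the additive viewpoint useful here? It lets us treat the items one at a time. By the minimax theorem we may assume that the instance comes from a known prior, although one with arbitrary correlations. The regret is then bounded by the expected number of surplus claims on each item, and the values disappear from the problem. What remains is a question about random order alone, and its answer also applies to classical problems with multiplicative objectives.

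\subsection{Our Contribution}

Our algorithm for a known prior is \emph{posterior sampling} (Section~\ref{sec:prelim}). When a buyer arrives, it draws a complete instance from the posterior and lets her claim her bundle in the optimum of that instance. As a warm-up, Section~\ref{sec:warm} treats items with $k$ copies. The number of claims on an item has mean $k$ and variance at most $k$, as for a Poisson variable. This gives regret $\sqrt k/2$ per item.

Next, in Section~\ref{sec:main}, we prove our main result, a regret of $3/8$ per item when $k=1$. It rests on the following inequality.
\begin{quote}
One of $n$ arbitrarily correlated objects is marked, and the objects are revealed in random order. After each one, toss a coin whose bias is the posterior probability that this object is the marked one. Then some coin shows heads with probability at least $5/8$.
\end{quote}

To see what is at stake, suppose that the observations carry no information. Then every coin has bias $1/n$, and the probability tends to $1-1/e$. One might expect information only to help, but in adversarial order it can hurt. If the mark is exposed just after the marked object has passed, the probability can fall to $1/2$. Random order limits such delays, because the latest object is a uniformly random member of the set seen so far. Our proof computes the rate of heads twice, forward in time from the posterior and backward in time from this symmetry, and plays the two computations against each other.

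On the negative side, Section~\ref{sec:lower} shows that every algorithm has regret at least $k^{k+1}e^{-k}/k!$ per item. This equals $1/e$ for $k=1$ and is asymptotic to $\sqrt{k/2\pi}$.

Finally, in Appendix~\ref{sec:further}, we apply the same inequality to competitive ratios. We also show that the optimal regret in adversarial order is exactly $1/2$ per item. The table summarizes the random-order results.

\begin{center}
\begin{tabular}{llll}
\hline
Problem & Earlier guarantee & This work & Limit\\
\hline
XOS auctions (regret per item) & $0.632$ \cite{KRTV13} & $0.375$ & $1/e\approx0.368$\\
Maximum coverage (ratio) & $0.5096$ \cite{BFFG19} & $0.625$ & $1-1/e\approx0.632$\\
AdWords, arbitrary bids (ratio) & $0.5096$ \cite{BFFG19} & $0.625$ & \\
Matching with free disposal (ratio) & $0.5368$ \cite{BC21} & $0.625$ & \\
\hline
\end{tabular}
\end{center}

\paragraph{What is not proved.}
We conjecture that $5/8$ can be replaced by $1-1/e$, which would make the first two rows tight, but we have not proved this. Our algorithms are obtained from the minimax theorem and have no useful bound on their running time, whereas the earlier ratios in the last three rows are attained in polynomial time. The ratio $5/8$ is not shown for all submodular objectives. The single-item gap of \cite{MMSWW26} is not affected.

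\subsection{Further Related Works}

\paragraph{Regret and Random-Order Auctions.}
Additive comparisons in optimal stopping go back to Hill and Kertz \cite{HK81,HK83}. Losses of order $\sqrt k$ for $k$ copies appear in \cite{Kle05,KRTV14,MMSWW26}. When XOS buyers have known independent distributions, the ratio $1-1/e$ is achievable \cite{EHKS18}. Esfandiari and Hajiaghayi \cite{EH26} recently showed that it is optimal even for i.i.d.\ buyers. Our lower bound for $k=1$ is an additive form of that fact. Like the adversarial-order bound, which is in the spirit of \cite{KPV13}, it uses a partition system of the type introduced by Feige \cite{Fei98}.

\paragraph{Online Matching and Ad Allocation.}
AdWords \cite{MSVV07} and matching with free disposal \cite{FKMMP09} admit the ratio $1-1/e$ when bids are small or capacities are large. Without such assumptions, the ratio $1/2$ was beaten in adversarial order by online correlated selection, with $0.5086$ \cite{FHTZ20} and $0.5368$ \cite{BC21} for free disposal, and $0.5016$ for AdWords \cite{HZZ20}. We borrow from \cite{FHTZ20,HZZ20} the representation of weights and budgets by intervals.

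\paragraph{Posterior Sampling and Backward Analysis.}
Posterior sampling is due to Thompson \cite{Tho33}. Combining a Bayesian algorithm with minimax duality is a known technique for bandits \cite{BDKP15}. The symmetry of the last arrival is the basis of \cite{KRTV13}. Averaging the state of an algorithm over all orders of the arrived set is used in recent work on matroid secretaries \cite{ABHM26,BDLSV26}. Our pairing of forward and backward rates was suggested by the decomposition of Lyons and Zheng \cite{LZ88}.

\section{Preliminaries}\label{sec:prelim}

There are $m$ items, each with $k$ copies, and $n\ge k$ buyers. The numbers $m,k,n$ are known. Buyer $i$ has an XOS valuation
\[
\theta_i(S)=\max_{a\in\mathcal A_i}\sum_{j\in S}a_j\qquad(S\subseteq[m]),
\]
where $\mathcal A_i\subseteq[0,1]^m$ is a finite set of \emph{clauses}. An adversary fixes the profile $\theta=(\theta_1,\dots,\theta_n)$, and the buyers arrive in uniformly random order. Each reveals her valuation and irrevocably receives a set of items. Every item goes to at most $k$ buyers. Let $\alg(\theta)$ be the total value obtained and $\opt(\theta)$ the offline optimum. The regret is
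\[
\sup_\theta\ \big(\opt(\theta)-\E[\alg(\theta)]\big).
\]

We may assume that the algorithm sees the index $i$ of each buyer. Indeed, it can give each arrival a uniformly random unused index, and the indexed profile is then independent of the order of the indices. In the analysis we generate the order by independent uniform times $t_i\in[0,1]$, and put $X_t=\{i:t_i\le t\}$. We write $\theta_X=(\theta_i)_{i\in X}$ and $X-i=X\setminus\{i\}$.

The following standard lemma holds for any online problem with $n$ arrivals and finitely many actions at each step. The order may be random or fixed.

\begin{lemma}\label{lem:minimax}
Let $T$ be a real function on profiles. Suppose that for every finitely supported prior on $\theta$, some algorithm has $\E[\alg(\theta)]\ge\E[T(\theta)]$. Then a single randomized algorithm has $\E[\alg(\theta)]\ge T(\theta)$ for every $\theta$.
\end{lemma}
\begin{proof}
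For a finite family of profiles, this is the minimax theorem for a finite game. In general, describe an algorithm by its distribution over actions at each history. The set of algorithms is then a product of simplices, so it is compact. The payoff on one profile is a continuous function of finitely many coordinates. Hence the algorithms that succeed on that profile form a closed set. These closed sets have the finite intersection property, so they have a common point.
\end{proof}

From now on $\theta$ is drawn from a finitely supported prior, independently of the times. For each profile fix an optimal allocation $(O_i(\theta))_{i\in[n]}$. Since valuations are monotone, we may assume that it gives each item to exactly $k$ buyers.

\begin{algorithm}[h]
\caption{Posterior Sampling}\label{alg:ps}
\For{each arriving buyer $i$}{
Let $X$ be the set of buyers seen so far, including $i$\;
Draw a fresh profile $\theta'$ from the prior conditioned on $\theta'_X=\theta_X$\;
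Buyer $i$ \emph{claims} $O_i(\theta')$ and receives the claimed items that are not sold out\;
}
\end{algorithm}

\begin{lemma}\label{lem:claims}
Let $N_j$ be the number of claims on item $j$. Then $\E[N_j]=k$, and Algorithm~\ref{alg:ps} satisfies
\[
\E[\opt-\alg]\le\sum_{j=1}^m\E[(N_j-k)^+].
\]
\end{lemma}
\begin{proof}
The profile $\theta'$ drawn for buyer $i$ has the same law as $\theta$. This gives $\E[N_j]=k$. Since $\theta'_i=\theta_i$, it also shows that the claimed bundles have total expected value $\E[\opt]$. Consider the clause that attains a buyer's value for her claimed bundle. It shows that she loses at most $1$ for each claimed item that is sold out. Item $j$ is refused $(N_j-k)^+$ times.
\end{proof}

It remains to study one item. Let $M=M(\theta)$ be the set of its $k$ owners in the optimum, and $N$ its number of claims. For $i\in X\subseteq[n]$ define
\[
p_i(X)=\Pr[i\in M\mid\theta_X],\qquad \ell(X)=\sum_{i\in X}p_i(X)=\E\big[|M\cap X|\ \big|\ \theta_X\big].
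\]
Given the profile and the times, the buyers claim the item independently, and buyer $i$ does so with probability $p_i(X_{t_i})$. Note that $\E[\ell(X_t)]=kt$.

Conditioning on $t_i=t$ gives $X_t$ the same law as conditioning on $i\in X_t$, an event of probability $t$. Hence, for nonnegative functions $h_i$ that may also depend on $\theta$,
\begin{equation}\label{eq:back}
\E\sum_{i=1}^n h_i(X_{t_i})=\int_0^1\frac1t\,\E\sum_{i\in X_t}h_i(X_t)\d t .
\end{equation}

\section{Warm-up: The Regret of Posterior Sampling from Two Moments}\label{sec:warm}

\begin{theorem}\label{thm:warm}
For every $k$, there is an algorithm with regret at most $m\sqrt k/2$.
\end{theorem}
\begin{proof}
Fix the times, and suppose that $i'$ arrives after $i$. Then $p_i(X_{t_i})$ is determined by the valuations seen when $i'$ arrives, so
\[
\E\big[p_i(X_{t_i})\,p_{i'}(X_{t_{i'}})\big]=\E\big[p_i(X_{t_i})\,\one[i'\in M]\big].
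\]
Sum over all later $i'$ and condition on $\theta_{X_{t_i}}$. The sum of the indicators becomes $k-\ell(X_{t_i})$. Now average over the times and apply \eqref{eq:back}:
\[
\E[N(N-1)]=2\,\E\sum_i p_i(X_{t_i})\big(k-\ell(X_{t_i})\big)
=2\int_0^1\frac{\E[\ell(X_t)(k-\ell(X_t))]}{t}\d t .
\]
By concavity the numerator is at most $k^2t(1-t)$, so $\E[N(N-1)]\le k^2$. Thus $\operatorname{Var}N\le k$, and
\[
\E[(N-k)^+]=\tfrac12\E|N-k|\le\sqrt k/2 .
\]
Lemmas~\ref{lem:claims} and~\ref{lem:minimax} finish the proof.
\end{proof}

For $k=1$ this gives only $1/2$, which is the adversarial-order value. Two moments cannot give more, since they allow $N$ to be uniform on $\{0,2\}$.

\section{Main Result: The Regret of Posterior Sampling with Unit Supply}\label{sec:main}

In this section $k=1$, and we write $M=\{o\}$. We call $o=o(\theta)$ the \emph{marked} buyer. Our goal is the following inequality, which uses nothing about valuations or optimality.

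\begin{theorem}\label{thm:hit}
For every finitely supported prior and every function $o(\theta)\in[n]$, we have $\Pr[N\ge1]\ge5/8$.
\end{theorem}

Since $\E[N]=1$, we have $\E[(N-1)^+]=\Pr[N=0]$. So Lemmas~\ref{lem:claims} and~\ref{lem:minimax} turn Theorem~\ref{thm:hit} into our regret bound.

\begin{theorem}\label{thm:main}
For XOS auctions with $m$ items in unit supply, there is an algorithm with regret at most $3m/8$.
\end{theorem}

\subsection{Regret Relaxation}

We reduce Theorem~\ref{thm:hit} to three differential inequalities for two real functions.

\begin{definition}
Given $\theta$, let $q(X)$ be the probability that the item is still unclaimed after the buyers in $X$, and no others, have arrived in uniformly random order.
\end{definition}

The number $q(X)$ is determined by $X$ and $\theta_X$. We call such functions \emph{local}. We have $q(\varnothing)=1$, and conditioning on the last arrival gives
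\begin{equation}\label{eq:rec}
|X|\,q(X)=\sum_{i\in X}(1-p_i(X))\,q(X-i).
\end{equation}

Let $Y_t=X_t-o$ be the set of unmarked buyers who have arrived by time $t$. For a local function $g$, write $\av g_t=\E[g(Y_t)]$. We drop the subscript when it is clear.

We will take $g=\ln q$, so we check that this is finite where it is used. If $o\notin X$, then $p_i(Z)<1$ for all $i\in Z\subseteq X$, because the true profile has positive probability. Hence $q(X)>0$. By locality, $q(X)$ and all $q(X-i)$ are positive whenever $\ell(X)<1$, and $q(X-i)>0$ whenever $p_i(X)>0$. Below, terms with a zero factor $1-\ell(X)$ or $p_i(X)$ are omitted.

\begin{lemma}\label{lem:id}
Let $g$ be local and $0<t<1$. With $X=X_t$, $\ell=\ell(X)$ and $p_i=p_i(X)$,
\begin{align}
\E[(1-\ell)\,g(X)]&=(1-t)\av g,\label{eq:a}\\
\E\sum_{i\in X}p_i\,g(X-i)&=t\av g,\label{eq:b}\\
\frac{\mathrm d}{\mathrm dt}\av g_t&=\frac1{t(1-t)}\,\E\Big[(1-\ell)\sum_{i\in X}\big(g(X)-g(X-i)\big)\Big].\label{eq:c}
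\end{align}
Moreover, $\Pr[N\ge1]=\int_0^1\av q_t\d t$.
\end{lemma}
\begin{proof}
By the definition of the posterior, the left sides of \eqref{eq:a} and \eqref{eq:b} equal $\E[\one[o\notin X]\,g(Y_t)]$ and $\E[\one[o\in X]\,g(Y_t)]$. The event $o\in X$ has probability $t$ and is independent of $(\theta,Y_t)$. This proves both identities.

Given $\theta$, the set $Y_t$ contains each unmarked buyer independently with probability $t$. Differentiating the resulting polynomial in $t$ gives
\[
\frac{\mathrm d}{\mathrm dt}\av g_t=\frac1t\,\E\sum_{i\in Y_t}\big(g(Y_t)-g(Y_t-i)\big).
\]
The sum is a local function of $Y_t$, so \eqref{eq:a} yields \eqref{eq:c}.

Finally, given $\theta$ and $X_{t_i}$, buyer $i$ makes the first claim with probability $p_i(X_{t_i})\,q(X_{t_i}-i)$. Sum over $i$ and apply \eqref{eq:back} and \eqref{eq:b}.
\end{proof}

If claims formed a Poisson process of rate $1$, the item would be unclaimed at time $t$ with probability $e^{-t}$. We measure the deviation from this case. Let $z=e^tq$ and $H(y)=y-1-\ln y\ge0$, and define
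\[
\beta(t)=\av z_t,\qquad \lambda(t)=\av{\ln z}_t,\qquad G(t)=\beta(t)-1-\lambda(t)=\av{H(z)}_t\ge0 .
\]
These functions are smooth on $[0,1]$, with $\beta(0)=1$ and $G(0)=0$. We need two scalar inequalities, which are proved in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:scalar}
\begin{enumerate}
\item[(a)] If $0<y\le e$, then $(\sqrt y-1)^2\le\frac35H(y)$.
\item[(b)] If $0<t<1$, $\delta\le1-t$ and $y>0$, then $\delta^2+\delta\ln y\ge-(1-t/2)H(y)$.
\end{enumerate}
\end{lemma}

The next lemma is the core of the proof. It says that $\beta$ can decrease only when the gap $G$ is positive, and it limits how fast $\lambda$ can fall.

\begin{lemma}\label{lem:three}
Let $C(t)=\frac{2-t}{2t(1-t)}$ and $\varepsilon(t)=-\frac{\ln(1-t)}t-1$. For $0<t<1$,
\begin{align}
\beta'&\ge-\frac{3t}{5(1-t)}\,G,\label{eq:I}\\
\lambda'&\ge-\varepsilon,\label{eq:II}\\
\lambda'&\ge-C\,G.\label{eq:III}
\end{align}
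\end{lemma}
\begin{proof}
Keep the notation of Lemma~\ref{lem:id}, and write $z_i=z(X-i)$. All sums range over $i\in X$.

\medskip\noindent\emph{Proof of \eqref{eq:I}.}
By \eqref{eq:rec}, $\sum_i(q(X)-q(X-i))=-\sum_ip_i\,q(X-i)$. So \eqref{eq:c} and \eqref{eq:b} give
\[
\beta'=\beta-\frac{\E[(1-\ell)\sum_ip_iz_i]}{t(1-t)}
=-\frac{t}{1-t}\,\beta+\frac{\E[\ell\sum_ip_iz_i]}{t(1-t)} .
\]
By Cauchy--Schwarz, Jensen's inequality and \eqref{eq:b},
\[
\E\Big[\ell\sum_ip_iz_i\Big]\ge\E\Big[\Big(\sum_ip_i\sqrt{z_i}\Big)^2\Big]\ge t^2\av{\sqrt z}^2 .
\]
Therefore
\[
\beta'\ge-\frac t{1-t}\Big(\av z-\av{\sqrt z}^2\Big)\ge-\frac t{1-t}\av{(\sqrt z-1)^2}.
\]
Since $z\le e$, Lemma~\ref{lem:scalar}(a) gives \eqref{eq:I}.

\medskip\noindent\emph{Proof of \eqref{eq:II}.}
When $\ell<1$, put $r_i=q(X-i)/q(X)$. Then \eqref{eq:c} and \eqref{eq:rec} read
\begin{equation}\label{eq:lam}
\lambda'=1-\frac{\E[(1-\ell)\sum_i\ln r_i]}{t(1-t)},\qquad\quad\sum_i\big((1-p_i)r_i-1\big)=0 .
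\end{equation}
Apply $\ln y\le y-1$ with $y=(1-p_i)r_i$. This gives
\[
\sum_i\ln r_i\le-\sum_i\ln(1-p_i)\le-\ln(1-\ell).
\]
The function $-(1-\ell)\ln(1-\ell)$ is concave and $\E[\ell]=t$. So the expectation in \eqref{eq:lam} is at most $-(1-t)\ln(1-t)$, which proves \eqref{eq:II}.

\medskip\noindent\emph{Proof of \eqref{eq:III}.}
Now apply $\ln y\le y-1$ with $y=r_i$. By \eqref{eq:lam},
\[
\sum_i(1-p_i)\ln r_i\le\sum_i(1-p_i)(r_i-1)=\ell .
\]
Hence $\sum_i\ln r_i\le\ell+\sum_ip_i\ln z_i-\ell\ln z(X)$. We multiply by $1-\ell$ and take expectations. Put $\delta=\ell-t$, so that $\E[\delta]=0$ and $\delta\le1-t$. By \eqref{eq:b} and \eqref{eq:a}, the three terms are
\begin{align*}
\E[\ell(1-\ell)]&=t(1-t)-\E[\delta^2],\\
\E\Big[(1-\ell)\sum_ip_i\ln z_i\Big]&=t(1-t)\lambda-\E\Big[\delta\sum_ip_i\ln z_i\Big],\\
\E[\ell(1-\ell)\ln z(X)]&=t(1-t)\lambda+\E[\delta(1-\ell)\ln z(X)] .
\end{align*}
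The terms containing $\lambda$ cancel. The weights $p_i$ and $1-\ell$ sum to $1$, so
\begin{align*}
\E\Big[(1-\ell)\sum_i\ln r_i\Big]-t(1-t)
&\le-\E\Big[\sum_ip_i\big(\delta^2+\delta\ln z_i\big)+(1-\ell)\big(\delta^2+\delta\ln z(X)\big)\Big]\\
&\le(1-t/2)\,\E\Big[\sum_ip_iH(z_i)+(1-\ell)H(z(X))\Big]\\
&=(1-t/2)\,G .
\end{align*}
The second line is Lemma~\ref{lem:scalar}(b), and the third is \eqref{eq:a} plus \eqref{eq:b}. Substituting in \eqref{eq:lam} proves \eqref{eq:III}.
\end{proof}

\subsection{Posterior Sampling Beats $5/8$}

Inequalities \eqref{eq:I} and \eqref{eq:III} are tight in the Poisson case $G=0$. We combine them so that all terms containing $G$ cancel or are nonnegative. Since $C(t)$ is large near $0$, we also need \eqref{eq:II} before time $1/4$, and this is the only reason that the constant falls below $1-1/e$. The multipliers are
\[
w(t)=e^{-t}-e^{-1},\qquad A(t)=\frac{1-t}{t}\,(0.115+0.087\,t).
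\]
Their properties are verified by hand in Appendix~\ref{sec:omitted}.

\begin{lemma}\label{lem:weights}
\begin{enumerate}
\item[(a)] On $(0,\frac14]$ we have $\frac32t\,w\,C\le e^{-t}$. Also, $\int_0^{1/4}(1-\frac32t)\,w\,\varepsilon\d t<0.007$.
\item[(b)] On $[\frac14,1)$ we have $0\le A\le w$ and $-A'\ge\frac{3t}{5(1-t)}(w-A)+AC$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:hit}]
By Lemma~\ref{lem:id} and integration by parts,
\[
\Pr[N\ge1]=\int_0^1e^{-t}\beta\d t=1-\frac1e+\int_0^1w\beta'\d t .
\]

On $[0,\frac14]$, write $\beta'=G'+\lambda'$. A convex combination of \eqref{eq:III} and \eqref{eq:II} gives $\lambda'\ge-\frac32t\,CG-(1-\frac32t)\varepsilon$. Using $G(0)=0$ and Lemma~\ref{lem:weights}(a),
\begin{align*}
\int_0^{1/4}w\beta'\d t
&\ge w(\tfrac14)G(\tfrac14)+\int_0^{1/4}\big(e^{-t}-\tfrac32t\,wC\big)G\d t-\int_0^{1/4}(1-\tfrac32t)\,w\varepsilon\d t\\
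&\ge w(\tfrac14)G(\tfrac14)-0.007 .
\end{align*}

On $[\frac14,1]$, write $w\beta'=AG'+(w-A)\beta'+A\lambda'$. Using $A(1)=0$, \eqref{eq:I}, \eqref{eq:III} and Lemma~\ref{lem:weights}(b),
\begin{align*}
\int_{1/4}^1w\beta'\d t
&\ge-A(\tfrac14)G(\tfrac14)+\int_{1/4}^1\Big(-A'-\frac{3t}{5(1-t)}(w-A)-AC\Big)G\d t\\
&\ge-w(\tfrac14)G(\tfrac14).
\end{align*}
Adding the two bounds, $\Pr[N\ge1]\ge1-1/e-0.007>5/8$.
\end{proof}

\section{Regret Lower Bound for General Algorithms}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every $k\ge1$ and $\gamma>0$, there are $n$ and $m$ for which every algorithm has regret at least $(k^{k+1}e^{-k}/k!-\gamma)\,m$. In particular, Theorem~\ref{thm:main} is false with any constant below $1/e$.
\end{theorem}

In the hard instance, the buyers can share the items perfectly if they all use the same label. Such a label exists, but an online algorithm is unlikely to use any label twice.

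\begin{example}\label{ex:lower}
Fix $n$, an integer $K$ and $\eta>0$. The items are all functions $y$ from $[K]$ to the $k$-element subsets of $[n]$. Let $S_{i,c}=\{y:i\in y(c)\}$. The \emph{menu} of buyer $i$ contains each label $c\in[K]$ independently with probability $\eta$. Her clauses are the zero vector and the indicator vectors of the sets $S_{i,c}$ with $c$ in her menu.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
If some label $c$ lies in every menu, then the bundles $S_{i,c}$ use each item exactly $k$ times. Hence $\E[\opt]\ge km\big(1-(1-\eta^n)^K\big)$.

Consider any algorithm. For each buyer $i$ who obtains positive value, let $d_i$ be a label in her menu whose clause attains this value. Her menu is independent of the past, so it contains a previously used label with probability at most $n\eta$. Thus the labels $d_i$ are distinct with probability at least $1-n^2\eta$.

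The total value is at most $\sum_y\min\big(k,\,|\{i:y\in S_{i,d_i}\}|\big)$. For distinct labels and a uniformly random item $y$, the events $y\in S_{i,d_i}$ are independent, each with probability $k/n$. So, with $Z\sim\mathrm{Bin}(n,k/n)$,
\[
\E[\alg]\le m\big(\E[\min(k,Z)]+kn^2\eta\big).
\]
Take $n$ large, then $\eta$ small, then $K$ large. The resulting lower bound on the regret per item approaches $\E[(k-\mathrm{Poisson}(k))^+]=k^{k+1}e^{-k}/k!$.
\end{proof}

\appendix

\section{Further Results with Posterior Sampling}\label{sec:further}

\subsection{Competitive Ratios for Online Allocation}

In each problem below, a known number $n$ of adversarially chosen requests arrive in uniformly random order. No bound on the weights or bids is assumed.
\begin{itemize}
\item \emph{Maximum coverage.} A request reveals a finite menu of subsets of a weighted universe, and the algorithm picks one. The payoff is the weight of the union. This includes online welfare maximization with explicitly given coverage valuations.
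\item \emph{AdWords.} Advertiser $a$ has budget $B_a$. Request $i$ reveals bids $b_{ia}\ge0$ and is assigned to one advertiser. Each advertiser pays the smaller of her budget and the sum of her assigned bids.
\item \emph{Matching with free disposal.} Advertiser $a$ has capacity $c_a$. Request $i$ reveals weights $w_{ia}\ge0$ and is assigned to one advertiser. Each advertiser contributes the sum of her $c_a$ largest assigned weights.
\end{itemize}

\begin{theorem}\label{thm:ratio}
Each of the three problems has a randomized algorithm with $\E[\alg]\ge\frac58\opt$ on every instance. For maximum coverage, no ratio above $1-1/e$ is possible.
\end{theorem}

We first allow the mark to be absent.

\begin{lemma}\label{lem:absent}
Let $o(\theta)\in[n]\cup\{\bot\}$, and let the claims be made with probabilities $p_i(X)=\Pr[o=i\mid\theta_X]$ as before. Then $\Pr[N\ge1]\ge\frac58\Pr[o\ne\bot]$.
\end{lemma}
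\begin{proof}
Assume that $\Pr[o\ne\bot]>0$. The proof of Lemma~\ref{lem:id} gives
\[
\Pr[N\ge1]=\int_0^1\E\big[\one[o\ne\bot]\,q(Y_t)\big]\d t .
\]
Let $\tilde p_i$ and $\tilde q$ be defined from the prior conditioned on $o\ne\bot$. On its support we have $p_i\le\tilde p_i$, and hence $q\ge\tilde q$. So the integral is at least $\Pr[o\ne\bot]$ times the corresponding integral for the conditioned prior. The latter is at least $5/8$ by Theorem~\ref{thm:hit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
For each problem we give a fixed measure space, and for each request and action a family of subsets called \emph{footprints}. They have two properties.
\begin{enumerate}
\item[(i)] For any actions and any choice of one footprint per action, the payoff is at least the measure of the union of the footprints.
\item[(ii)] For every instance, some actions and footprints have a union of measure $\opt$.
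\end{enumerate}

For coverage, the footprint is the chosen set itself.

For AdWords, the space is the disjoint union of the intervals $[0,B_a]$. The footprints of assigning $i$ to $a$ are the subintervals of $[0,B_a]$ of length at most $b_{ia}$. Property (i) is immediate. For (ii), lay the bids of an optimal assignment end to end and truncate at the budgets.

For free disposal, the space has $c_a$ copies of $[0,\infty)$ for each advertiser $a$. The footprints of assigning $i$ to $a$ are the intervals $[0,w_{ia}]$ in these copies. Each copy contributes the weight of at most one request, which gives (i). For (ii), put the $c_a$ heaviest requests of $a$ in different copies.

Now fix a finitely supported prior, and choose actions and footprints as in (ii) for each profile. When request $i$ arrives, draw $\theta'$ from the posterior and use the action and footprint of $i$ in $\theta'$. For a point $u$ of the space, let $o_u(\theta)$ be the smallest index whose footprint in $\theta$ contains $u$, or $\bot$ if there is none. The footprint used for request $i$ contains $u$ whenever $o_u(\theta')=i$. By Lemma~\ref{lem:absent}, the point $u$ is covered with probability at least $\frac58\Pr[o_u\ne\bot]$. Integrating over $u$ gives $\E[\alg]\ge\frac58\E[\opt]$. The actions, as opposed to the footprints, form a finite set at each step, so Lemma~\ref{lem:minimax} applies.

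For the negative result, take Example~\ref{ex:lower} with $k=1$. Offer request $i$ the empty set and the sets $S_{i,c}$ with $c$ in its menu. The proof of Theorem~\ref{thm:lower} shows that $\E[\opt]/m$ tends to $1$, while $\E[\alg]/m$ is at most $1-1/e$ in the limit.
\end{proof}

\subsection{Adversarial Arrival Order}

The next theorem shows that the improvement in Theorem~\ref{thm:main} is due to random order.

\begin{theorem}
Suppose that $k=1$ and the buyers arrive in the fixed order $1,\dots,n$. Then regret $m/2$ is achievable, and no smaller constant is.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:ps} and fix an item. Let $Q_i=\prod_{j<i}(1-p_j([j]))$ be the probability, given $\theta$, that it is unclaimed when $i$ arrives. Then
\[
\Pr[N\ge1]=\sum_i\E\big[Q_i\,p_i([i])\big]=\E[Q_o]\ge\Pr[N=0].
\]
So $\Pr[N=0]\le1/2$, and Lemmas~\ref{lem:claims} and~\ref{lem:minimax} give the upper bound.

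For the lower bound, let the items be all $n\times K$ matrices $y$ with entries in $[D]$, and put $\rho=1/D$. Draw $c_1,\dots,c_n$ independently and uniformly from $[K]$. The clauses of buyer $i$ are the indicator vectors of
\[
S_{i,c}=\{y:\ y_{i,c}=1\text{ and }y_{j,c_j}\ne1\text{ for all }j<i\},\qquad c\in[K].
\]
The sets $S_{i,c_i}$ are disjoint, so $\opt\ge m(1-(1-\rho)^n)$.

For any algorithm, let $d_i$ index a clause that attains the value of buyer $i$. It is independent of $c_i$. So with probability at least $1-n/K$ we have $d_i\ne c_i$ for all $i$. On this event, consider an item $y\in\bigcup_iS_{i,d_i}$ and the first $i$ with $y\in S_{i,d_i}$. Then $y_{i,d_i}=1$, and the $2(i-1)$ entries $y_{j,c_j},y_{j,d_j}$ with $j<i$ differ from $1$. Hence
\[
\alg\le m\sum_{i\ge1}\rho(1-\rho)^{2(i-1)}=\frac m{2-\rho}.
\]
Take $D$ large, then $n$ large, then $K$ large.
\end{proof}

\section{Omitted Proofs in Section~\ref{sec:main}}\label{sec:omitted}

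Both proofs use the elementary bound
\begin{equation}\label{eq:pade}
e^{-u}\ge\frac{2-u}{2+u}\qquad(0\le u<2),
\end{equation}
which follows from the power series of $\ln\frac{2+u}{2-u}$.

\subsection{Proof of Lemma~\ref{lem:scalar}}

\emph{(a)} Put $x=\sqrt y$ and $F(x)=3(x^2-1-2\ln x)-5(x-1)^2$. Then $F'(x)=(x-1)(6/x-4)$. So $F$ decreases on $(0,1]$, increases on $[1,\frac32]$, and decreases afterwards. We have $F(1)=0$ and
\[
F(\sqrt e)=3(e-2)-5(\sqrt e-1)^2>2.15-2.11>0 .
\]
Thus $F\ge0$ on $(0,\sqrt e]$.

\emph{(b)} Put $\kappa=1-t/2$ and $x=\delta/\kappa<1$. The function $x\ln y+H(y)$ is minimized at $y=1-x$. So it suffices to show that
\[
\kappa x^2\ge x+(1-x)\ln(1-x).
\]
If $x<0$, the right side equals $\int_x^0\ln(1-s)\d s\le x^2/2$, and $\kappa\ge1/2$. If $0\le x<1$, then \eqref{eq:pade} with $u=2x/(2-x)$ gives $\ln(1-x)\le-2x/(2-x)$. The right side is then at most $x^2/(2-x)$, and $\kappa(2-x)=2-t-\delta\ge1$. \qed

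\subsection{Proof of Lemma~\ref{lem:weights}}

\emph{(a)} With $u=1-t\in(0,1)$, inequality \eqref{eq:pade} gives
\[
\tfrac32t\,wC=e^{-t}\cdot\frac34(1+u)\,\frac{1-e^{-u}}u\le e^{-t}\cdot\frac34\cdot\frac{2(1+u)}{2+u}\le e^{-t}.
\]
On $[0,\frac14]$ we have $w\le0.633-0.88t$, by convexity of $w$ and a check of the two endpoints. Also,
\[
\varepsilon=\sum_{j\ge1}\frac{t^j}{j+1}\le\frac t2+\frac{t^2}{3(1-t)}\le\frac t2+\frac49t^2 .
\]
Hence $(1-\frac32t)\varepsilon\le t(0.5-0.3t)$, and the integral is at most
\[
\int_0^{1/4}\big(0.3165\,t-0.6299\,t^2+0.264\,t^3\big)\d t<0.00687 .
\]

\emph{(b)} Let $B(t)=0.115+0.087t$ and
\[
v(t)=\frac{w(t)}{1-t}=\int_0^1e^{-t-s(1-t)}\d s .
\]
The integral form shows that $v$ is convex and decreasing, with $v'\ge-e^{-t}/2$. Moreover, $0.547<v(\frac14)<0.548$ and $v(1)=1/e<0.368$.

Clearly $A\ge0$. The inequality $A\le w$ says that $0.115/t+0.087\le v(t)$. At $t=\frac14$ the left side is $0.547$, so it holds there. On $[\frac14,\frac12]$ the left side has derivative at most $-0.46$, while $v'\ge-0.39$. On $[\frac12,1]$ the left side is at most $0.317<1/e$.

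For the last inequality, substitute $A=(1-t)B/t$ and multiply by $t$. It becomes
\[
\Big(\frac12+\frac35t\Big)B-(1-t)B'\ \ge\ \frac35t^2v .
\]
By convexity, $v\le0.608-0.24t$ on $[\frac14,1]$. So the left side minus the right side is at least
\begin{multline*}
0.144\,t^3-0.3126\,t^2+0.1995\,t-0.0295\\
=0.144\,\big(t-\tfrac14\big)(1-t)^2+\big(0.0114\,t^2-0.0165\,t+0.0065\big).
\end{multline*}
The first term is nonnegative on $[\frac14,1]$. The quadratic is positive because $0.0165^2<4\cdot0.0114\cdot0.0065$. \qed

\end{document}
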